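\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\adv}{\operatorname{adv}}
\newcommand{\CC}{\operatorname{CC}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\title{No Names Attached: The Communication Cost of Testing Correlation Across Unlabeled Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
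\maketitle

\begin{abstract}
Deciding whether two networks are correlated is a basic step in network de-anonymization and in comparative biology.
If the networks are held by two parties who agree on the vertex labels, an edge correlation $\rho$ can be detected by exchanging $\Theta(\rho^{-2})$ bits.
We study the cost of this test when the vertex correspondence is unknown.
For Gaussian Wigner and dense Erd\H{o}s--R\'enyi networks on $n$ vertices, we prove that $\Omega(\rho^{-4}\log^2(1/\rho))$ bits are necessary, even with shared randomness and unlimited interaction.
A single message of $O(\rho^{-4}\log^2 n)$ bits is sufficient once $\rho^2$ exceeds a constant multiple of $\log n/n$, which is the order of the detection threshold.
The communication complexity is therefore $\Theta(\rho^{-4}\log^2 n)$ whenever $\rho$ is polynomially small and lies in this range.
The lower bound comes from a general theorem converting low-degree hardness into communication hardness, which rests on an inequality between complex and real Gaussian noise.
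As an application, we obtain memory lower bounds for multi-pass streaming tests.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Pairs of networks that describe the same objects under different names arise in many fields, including social network analysis \cite{NS09,PG11}, systems biology \cite{SXB08} and connectomics \cite{V15}.
Before trying to align such a pair, one would like to know whether the two networks are related at all.
This question was posed as a hypothesis test for correlated random graphs in \cite{BCLSS19}.
Much is now known about its statistical thresholds \cite{WXY23,DD23}, its efficient tests \cite{MWXY24}, its low-degree computational barriers \cite{DDL23}, and the number of vertices that must be sampled \cite{HY25}.

In all of this work, a single analyst sees data from both networks.
Often the networks belong to different organizations, and the scarce resource is the amount of information that passes between them.
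Testing under communication constraints goes back to \cite{AC86}, and has been studied for correlated vectors \cite{CGMS17,HLPS19,ST20,DS18} and for planted structures in a single data set \cite{RWYZ21,DH22}.
When the coordinates of the two inputs are aligned (the ``labeled'' setting), the cost of detecting a correlation $\rho$ is known.
It is $\Theta(\rho^{-2})$ bits, however many rounds are used \cite{HLPS19}, and this is closely tied to the Gap-Hamming lower bound \cite{CR12,GSTW23}.
When the correspondence is hidden (the ``unlabeled'' setting), the only lower bound we are aware of is the same $\Omega(\rho^{-2})$, obtained by revealing the correspondence to both parties.

This paper has two goals.
The first is to find the cost in the unlabeled setting (Section \ref{sec:theory}).
We show that hiding the labels squares the cost, up to logarithms, and we determine the logarithms when $\rho$ is polynomially small in the number of vertices.
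The second is to isolate the reason for this increase (Section \ref{sec:versus}).
We show that if a hidden relabeling defeats all polynomials of degree $D$, then it also defeats all protocols that use a small multiple of $D/\rho^2$ bits.
Section \ref{sec:stream} draws a consequence for streaming algorithms, and the main proofs are in Appendix \ref{app:proofs}.
We begin with notation and a precise statement of the problem.

\subsection{Notation}

Write $[n]=\{1,\dots,n\}$, let $S_n$ be the group of permutations of $[n]$, and put $N=\binom n2$.
A network on $[n]$ is a vector $\bA=(A_e)\in\R^N$ indexed by the unordered pairs $e=\{u,v\}$.
For $\pi\in S_n$, the relabeled network $\bB^\pi$ has entries $B^\pi_e=B_{\pi(e)}$, where $\pi(e)=\{\pi(u),\pi(v)\}$.

The standard Gaussian measure on $\R^N$ is denoted $\gamma$.
We write $\langle f,g\rangle=\int fg\,d\gamma$, with no complex conjugation, and $\|f\|_2$ for the norm in $L^2(\gamma)$.
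Logarithms are natural unless a base is shown.
The symbols $O,\Omega,\Theta,o$ have their usual meanings.

\subsection{Distributed testing}
\label{sec:dist}

Alice holds a network $\bA$ and Bob holds a network $\bB$.
They wish to test
\[
H_0:\ \bA\text{ and }\bB\text{ are independent}\qquad\text{versus}\qquad
H_1:\ \bA\text{ and }\bB^\pi\text{ are edgewise correlated},
\]
where $\pi$ is known to neither of them.
The laws $\PP_0$ and $\PP_1$ of the data under the two hypotheses are specified in Section \ref{sec:models}.

\begin{defn}
In a \emph{protocol} $\Pi$, the parties share a random string that is independent of the data, and they send bits to one another.
The random string and the bits sent so far determine who speaks next and when to stop.
Each bit is a measurable function of the speaker's network, the random string and the earlier bits.
The last bit is the decision.
The \emph{cost} of $\Pi$ is the largest number of bits it ever sends, and its \emph{advantage} is the gap between its power and its level,
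\[
\adv(\Pi)=\big|\PP_1(\Pi\text{ rejects }H_0)-\PP_0(\Pi\text{ rejects }H_0)\big|.
\]
The \emph{communication complexity} $\CC(n,\rho)$ is the least cost of a protocol with advantage at least $2/3$.
\end{defn}

Neither the number of rounds nor the local computation is restricted.
We use only one property of protocols, which is standard \cite{KN97}.
Once the random string is fixed, a protocol of cost $c$ partitions the input space into at most $2^c$ measurable \emph{rectangles} $R_1\times R_2$, one for each transcript, and its decision is constant on each rectangle.

\subsection{Motivating example: sending a subnetwork}
\label{sec:motive}

The following informal calculation shows where the exponent $4$ comes from.
Suppose that two laboratories each hold a weighted network with standardized edge weights.
If their labels agree, the first laboratory can send the signs of $m$ of its weights.
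The second multiplies these by its own weights on the same edges and adds the products.
The sum has mean of order $\rho m$ and standard deviation $\sqrt m$, so $m$ of order $\rho^{-2}$ is enough.

If the labels do not agree, the second laboratory must search for the edges that were sent.
When these edges span $s$ vertices, there are about $n^s$ places to look.
The best spurious placement then scores about $\sqrt{2ms\log n}$, and the true placement stands out only if $\rho^2m$ exceeds a multiple of $s\log n$.
Since $m\le\binom s2$, the cheapest choice is a complete subnetwork on about $\rho^{-2}\log n$ vertices.
This takes about $\rho^{-4}\log^2n$ bits.

The calculation covers only one kind of protocol.
The laboratories could instead exchange degree sequences, eigenvalues or subgraph counts, none of which require a search.
They could also narrow down the correspondence over many rounds.
Our main result is that, for polynomially small $\rho$, no such strategy saves more than a constant factor.

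\subsection{Random graph models}
\label{sec:models}

We work in the two standard models of this literature \cite{PG11,WXY23}.

\begin{defn}
In the \emph{Gaussian Wigner model} with correlation $\rho\in(0,1]$, the entries of $\bA$ and $\bB$ are independent standard normal variables under $\PP_0$.
Under $\PP_1$, a permutation $\pi\in S_n$ is drawn uniformly.
Given $\pi$, the pairs $(A_e,B^\pi_e)$ are independent, and each is bivariate normal with standard marginals and correlation $\rho$.
The \emph{Erd\H{o}s--R\'enyi model} with density $p\in(0,1)$ is defined in the same way, with Bernoulli$(p)$ variables in place of normal ones.
\end{defn}

\begin{rem}
\label{rem:IT}
In the Gaussian model, Wu, Xu and Yu \cite{WXY23} proved that the total variation distance between $\PP_0$ and $\PP_1$ tends to $1$ if $\rho^2\ge4\log n/(n-1)$.
They also proved that it tends to $0$ if $\rho^2\le(4-\epsilon)\log n/n$ for a fixed $\epsilon>0$.
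Below this threshold, no amount of communication helps.
\end{rem}

\subsection{Noise operators}
\label{sec:noise}

For $k\in\mathbb Z_{\ge0}^N$, let $h_k$ be the corresponding product of normalized Hermite polynomials, and let $|k|=\sum_ek_e$.
The $h_k$ form an orthonormal basis of $L^2(\gamma)$.
For complex $z$ with $|z|\le1$, the \emph{noise operator} $T_z$ is the contraction of $L^2(\gamma)$ defined by $T_zh_k=z^{|k|}h_k$.
Thus
\begin{equation}
\label{eq:series}
\langle f,T_zg\rangle=\sum_kz^{|k|}\langle f,h_k\rangle\langle g,h_k\rangle .
\end{equation}
For real $t\in[-1,1]$, Mehler's formula gives $\langle f,T_tg\rangle=\E f(X)g(Y)$, where the pairs $(X_e,Y_e)$ are independent standard normal pairs with correlation $t$.
Equation \eqref{eq:series} therefore lets us evaluate the probability of a rectangle at a complex correlation.

\section{Distributed network testing in theory}
\label{sec:theory}

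\subsection{Power analysis and the effect of the communication budget}

We give two theorems for the Gaussian model, one for each side of the transition, and then turn to unweighted graphs.
With a small budget, the power of every test is essentially equal to its level.
With a large budget, the protocol of Section \ref{sec:motive} drives both error probabilities to zero.

\subsubsection{Small budget regime}

The first theorem is our main result.
It is not asymptotic, and its proof is in Appendix \ref{pf:lower}.

\begin{theorem}
\label{thm:lower}
Consider the Gaussian Wigner model with $n\ge2$ and $0<\rho\le1/16$.
Every protocol $\Pi$ of cost
\[
c\le\frac{\log^2(1/\rho)}{50\,\rho^4}
\]
satisfies $\adv(\Pi)\le3\sqrt\rho$.
\end{theorem}

When $\rho\to0$, the theorem rules out even a small constant advantage.
Since $\pi$ is uniform under $\PP_1$, it applies in particular to tests that must have high power for every $\pi$.

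\subsubsection{Large budget regime}

The second theorem holds all the way down to the threshold in Remark \ref{rem:IT}.
Bob's statistic is the maximal overlap statistic of \cite{WXY23}, applied to a subnetwork of Alice's.
A similar statistic is used in \cite{HY25}, where both networks are subsampled and order $\rho^{-2}n\log n$ entries are needed for small $\rho$.
Here Bob keeps his whole network, which allows a shorter message.
The proof is in Appendix \ref{pf:upper}.

\begin{theorem}
\label{thm:upper}
Fix $\epsilon>0$, and consider the Gaussian Wigner model with $\rho^2\ge(4+\epsilon)\log n/n$.
There is a protocol of cost $O(\rho^{-4}\log^2n)$ whose level tends to $0$ and whose power tends to $1$ as $n\to\infty$.
It consists of one message from Alice followed by Bob's decision, and the implied constant depends only on $\epsilon$.
\end{theorem}

If $\rho^2\le n^{-\delta}$, then $\log(1/\rho)\ge\frac\delta2\log n$, and $3\sqrt\rho<2/3$ for large $n$.
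The two theorems then match.

\begin{cor}
\label{cor:tight}
Fix $\epsilon,\delta>0$.
In the Gaussian Wigner model, uniformly over $(4+\epsilon)\log n/n\le\rho^2\le n^{-\delta}$,
\[
\CC(n,\rho)=\Theta\!\left(\frac{\log^2n}{\rho^4}\right).
\]
\end{cor}

For example, if $\rho=n^{-\alpha}$ with $0<\alpha<1/2$, then hiding the labels raises the cost from $\Theta(n^{2\alpha})$ to $\Theta(n^{4\alpha}\log^2n)$.
If $\rho^2$ is within a constant factor of the detection threshold, then $\Omega(n^2)$ bits are needed, which is a constant number for every pair of vertices.

\subsubsection{Distributed testing in Erd\H{o}s--R\'enyi graphs}

The same behavior occurs for unweighted graphs of any fixed density.
The proof of the next theorem is in Appendix \ref{pf:ER}.

\begin{theorem}
\label{thm:ER}
Fix $p\in(0,1)$, and consider the Erd\H{o}s--R\'enyi model with density $p$.
There are constants $\kappa,K>0$, depending only on $p$, for which the following hold.
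\begin{itemize}
\item[i.] If $\rho\le\kappa/16$, then every protocol of cost at most $\frac1{50}(\kappa/\rho)^4\log^2(\kappa/\rho)$ has advantage at most $3\sqrt{\rho/\kappa}$.
\item[ii.] If $\rho^2\ge K\log n/n$, then there is a protocol of cost $O(\rho^{-4}\log^2n)$ whose level tends to $0$ and whose power tends to $1$.
\end{itemize}
In particular, for each fixed $\delta>0$, we have $\CC(n,\rho)=\Theta(\rho^{-4}\log^2n)$ whenever $K\log n/n\le\rho^2\le n^{-\delta}$.
\end{theorem}

\section{Labeled versus unlabeled testing}
\label{sec:versus}

Theorem \ref{thm:lower} is an instance of a bound that holds for any group of hidden relabelings.
Let $\Gamma$ be a group of permutations of the $N$ coordinates.
The \emph{$\Gamma$-model} is the Gaussian model in which $\pi$ is drawn uniformly from $\Gamma$.
The labeled problem corresponds to the trivial group, and the unlabeled problem corresponds to $S_n$ acting on pairs.
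Let $m_\ell(\Gamma)$ be the number of orbits of $\Gamma$ on $\{k\in\mathbb Z_{\ge0}^N:|k|=\ell\}$.
Equivalently, it is the dimension of the space of $\Gamma$-invariant homogeneous polynomials of degree $\ell$.
The following theorem is proved in Appendix \ref{pf:lift}.

\begin{theorem}
\label{thm:lift}
In the $\Gamma$-model, let $\Pi$ be a protocol of cost $c$.
For every integer $D\ge0$ and every $r$ with $2\rho\le r\le1/2$,
\begin{equation}
\label{eq:lift}
\adv(\Pi)\le\frac12\Big(\sum_{\ell=1}^Dm_\ell(\Gamma)\rho^{2\ell}\Big)^{1/2}+2^{1+cr^2}\Big(\frac\rho r\Big)^{D+1}.
\end{equation}
In particular, if $\rho\le1/4$, then the choice $r=2\rho$ makes the last term equal to $2^{4\rho^2c-D}$.
\end{theorem}

The square root in \eqref{eq:lift} is the norm of the centered likelihood ratio, truncated to degree $D$ in each network.
Smallness of this norm is widely used as heuristic evidence of computational hardness \cite{H18,KWB22}; see \cite{MWXY24,DDL23} for correlated graphs and \cite{HKKLMT26} for some rigorous consequences.
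Theorem \ref{thm:lift} shows that in the present setting it implies an unconditional lower bound of order $D/\rho^2$ on communication.

\begin{example}
Let $\Gamma$ be trivial and $c\ge4$.
Taking $D=0$ and $r=c^{-1/2}$ in \eqref{eq:lift} gives $\adv(\Pi)\le4\rho\sqrt c$.
(If $2\rho>r$, this bound is trivial.)
This recovers the order $\rho^{-2}$ of the labeled lower bound in \cite{HLPS19}.
\end{example}

In the unlabeled problem, $m_\ell(S_n)$ is the number of isomorphism classes of loopless multigraphs with $n$ vertices and $\ell$ edges.
There are few enough of these that $D$ can be taken much larger.
Low-degree norms are computed by counting unlabeled graphs in \cite{MWXY24,DDL23}, and the squared logarithm below has the same origin as the one in Lupanov's count of graphs with a given number of edges \cite{L59}.
We give a direct proof in Appendix \ref{pf:lower}.

\begin{prop}
\label{prop:count}
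If $n\ge2$, $0<\rho\le1/16$ and $D\le\log^2(1/\rho)/(6\rho^2)$, then
\[
\sum_{\ell=1}^Dm_\ell(S_n)\rho^{2\ell}\le16\rho .
\]
\end{prop}

Thus one factor of $\rho^{-2}$ in Theorem \ref{thm:lower} is the degree needed to see through the relabeling.
The other is the number of bits needed for each unit of degree.

\begin{rem}
Write the power of a protocol as a series $\sum_\ell a_\ell\rho^\ell$.
The information inequality of \cite{HLPS19} holds separately for each $\pi$, and it does not show that averaging over $\pi$ costs anything further.
Bounds on the Fourier growth of protocols do control quantities like $a_\ell$.
They are of size $O(c)^\ell$ in \cite{GRT21}, and are improved at the first two levels in \cite{GSTW23}.
To reach the exponent $4$ we need a bound of size $O(c/\ell)^{\ell/2}$, with no further loss, at levels $\ell$ of order $\rho^{-2}\log^2(1/\rho)$ and beyond.
We obtain it by proving that the series is at most $2^{c|z|^2}$ in modulus at each complex point $z$ with $|z|\le1/2$.
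\end{rem}

\section{Testing with limited memory}
\label{sec:stream}

Consider a randomized algorithm that reads the entries of $\bA$ and then those of $\bB$, makes $P$ such passes, and keeps at most $M\ge1$ bits of memory.
Alice and Bob can run it by handing over the memory whenever the stream moves from one network to the other.
The resulting protocol has cost at most $(2P-1)M+1$, so Theorem \ref{thm:ER} gives the following.

\begin{cor}
Fix $p\in(0,1)$ and $\delta>0$, and consider the Erd\H{o}s--R\'enyi model with $\rho^2\le n^{-\delta}$.
Any streaming test with advantage at least $2/3$ satisfies $PM=\Omega(\rho^{-4}\log^2n)$.
\end{cor}

When $\rho^2=\Theta(\log n/n)$, a test with a bounded number of passes therefore needs $\Omega(n^2)$ bits of memory.
Up to a constant factor, this is the space needed to store both graphs.

\section{Conclusions}

We have measured the effect of an unknown vertex correspondence on the communication needed to test for network correlation.
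For polynomially small correlations, the cost rises from $\Theta(\rho^{-2})$ to $\Theta(\rho^{-4}\log^2n)$.
Sending one induced subnetwork is optimal up to a constant factor, and interaction does not change the order.

Several questions remain.
When $\rho$ is small but of the form $n^{-o(1)}$, our upper and lower bounds differ by a factor of order $(\log n/\log(1/\rho))^2$, and we do not determine the exact order.
Our results for unweighted graphs assume a fixed density, so sparse graphs are not covered.
Finally, our protocol asks Bob to carry out an exhaustive search.
It would be interesting to know the cost of testing when both parties must also run in polynomial time.

\appendix

\section{Proofs of main and supporting results}
\label{app:proofs}

All of our lower bounds rest on one analytic inequality and its corollary for rectangle partitions, so we begin with these.

The inequality belongs to the theory of complex hypercontractivity \cite{W79,E89}.
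We prove it with Janson's flow \cite{J97,IV17}, which reduces a global inequality to a comparison of Hessians; general versions of this reduction for several functions appear in \cite{IK25}.
Purely imaginary noise applied to nonnegative functions on the discrete cube is used in \cite{CLWW26} to prove a level-two inequality.
Here the noise parameter must range over a whole disc.
We handle this by running the flow on a function of two arguments, one of which has a negative exponent.
The result compares the complex noise $T_z$ with the real noise $T_{\operatorname{Re}z}$.

\begin{theorem}
\label{thm:complex}
Let $a>2$, and let $z=t+iy$ satisfy $|t|+\sqrt{a-1}\,|y|\le1$.
For all nonnegative $f,g\in L^2(\gamma)$,
\begin{equation}
\label{eq:complex}
|\langle f,T_zg\rangle|\le\langle f,T_tg\rangle^{1-2/a}\,\big(\|f\|_2\|g\|_2\big)^{2/a}.
\end{equation}
\end{theorem}

\begin{proof}
Define $\Phi(u,v)=|u|^av^{2-a}$ on $\C\times(0,\infty)$.
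Since $a>2$, this is a $C^2$ function of three real variables.
Write $D^2\Phi[u',v']$ for its second derivative in the direction $(u',v')\in\C\times\R$.

\medskip\noindent\emph{Step 1: a Hessian comparison.}
We claim that at every point $(u,v)$, and for every direction $(u',v')$,
\begin{equation}
\label{eq:hess}
D^2\Phi[zu',tv']\le D^2\Phi[u',v'].
\end{equation}
Both sides vanish when $u=0$.
Otherwise write $u'=u\xi$ and $v'=v\eta$, where $\xi=\xi_1+i\xi_2\in\C$ and $\eta\in\R$.
Expanding $|1+\lambda\xi|^a(1+\lambda\eta)^{2-a}$ to second order in the real variable $\lambda$ gives $D^2\Phi[u',v']=\Phi(u,v)\,Q(\xi,\eta)$, where
\begin{align*}
Q(\xi,\eta)&=\big(a\xi_1-(a-2)\eta\big)^2-a\xi_1^2+a\xi_2^2+(a-2)\eta^2\\
&=(a-1)(a-2)\Big(\eta-\frac{a\xi_1}{a-1}\Big)^2+\frac a{a-1}\,\xi_1^2+a\xi_2^2 .
\end{align*}
The second line shows that $\sqrt Q$ is a norm on $\C\times\R$.
Evaluating the first line at $(i\xi,0)$ and comparing with the second gives
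\[
Q(i\xi,0)=a(a-1)\xi_2^2+a\xi_1^2\le(a-1)\,Q(\xi,\eta).
\]
Since $(z\xi,t\eta)=t(\xi,\eta)+y(i\xi,0)$, the triangle inequality yields
\[
\sqrt{Q(z\xi,t\eta)}\le\big(|t|+\sqrt{a-1}\,|y|\big)\sqrt{Q(\xi,\eta)}\le\sqrt{Q(\xi,\eta)} .
\]
This proves \eqref{eq:hess}.

\medskip\noindent\emph{Step 2: the flow.}
Suppose for now that $g(x)=\sum_\omega c_\omega e^{i\omega\cdot x}$ is a finite sum over frequencies $\omega\in\R^N$, that $g$ is real valued, and that $g\ge\delta>0$.
We show that
\begin{equation}
\label{eq:flow}
\int|T_zg|^a\,(T_tg)^{2-a}\,d\gamma\le\int g^2\,d\gamma .
\end{equation}
For $|w|\le1$, $s\in[0,1]$ and $\zeta\in\C^N$, put
\[
G_w(s,\zeta)=\sum_\omega c_\omega\exp\Big(i\omega\cdot\zeta-\tfrac12s(1-w^2)|\omega|^2\Big).
\]
Then $G_w(0,\cdot)=g$ on $\R^N$, and $\partial_sG_w=\frac12(1-w^2)\Delta_\zeta G_w$.
The generating function of the Hermite polynomials gives $T_wg(x)=G_w(1,wx)$.
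Let $Z,Z'$ be independent with law $\gamma$.
For real $\zeta$ we have $G_t(s,\zeta)=\E\,g\big(\zeta+\sqrt{s(1-t^2)}\,Z\big)\ge\delta$.

For $x,x'\in\R^N$, define
\[
U=G_z(s,zx+x'),\qquad V=G_t(s,tx+x'),\qquad\Psi(s,x,x')=\Phi(U,V),
\]
and let $J(s)=\E\,\Psi(s,\sqrt s\,Z,\sqrt{1-s}\,Z')$.
Then $J(0)$ is the right side of \eqref{eq:flow}, and $J(1)$ is the left side.
The function $V$ is bounded above and below by positive constants, and $U$, $V$ and their derivatives grow at most exponentially in $|x|$.
Hence $J$ is continuous on $[0,1]$, and we may differentiate under the expectation and integrate by parts.
For $0<s<1$, this gives
\[
J'(s)=\E\Big[\partial_s\Psi+\tfrac12\Delta_x\Psi-\tfrac12\Delta_{x'}\Psi\Big].
\]
Let $U_e,V_e$ denote the derivatives of $G_z,G_t$ in $\zeta_e$, and let $\Delta U,\Delta V$ denote their Laplacians in $\zeta$, evaluated at the same points as $U,V$.
With $D\Phi$ the real-linear first derivative of $\Phi$, the chain rule gives
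\begin{align*}
\partial_s\Psi&=\tfrac12D\Phi\big[(1-z^2)\Delta U,\,(1-t^2)\Delta V\big],\\
\Delta_x\Psi&=D\Phi\big[z^2\Delta U,\,t^2\Delta V\big]+\sum_eD^2\Phi[zU_e,tV_e],\\
\Delta_{x'}\Psi&=D\Phi\big[\Delta U,\,\Delta V\big]+\sum_eD^2\Phi[U_e,V_e].
\end{align*}
The terms involving $D\Phi$ cancel, and so by \eqref{eq:hess},
\[
J'(s)=\frac12\sum_e\E\Big(D^2\Phi[zU_e,tV_e]-D^2\Phi[U_e,V_e]\Big)\le0 .
\]
Thus $J(1)\le J(0)$, which is \eqref{eq:flow}.

\medskip\noindent\emph{Step 3: H\"older's inequality and approximation.}
For $g$ as in Step 2, we have the pointwise identity
\[
f\,|T_zg|=(f\,T_tg)^{1-2/a}\,(f^2)^{1/a}\,\big(|T_zg|^a(T_tg)^{2-a}\big)^{1/a}.
\]
The three outer exponents add up to $1$, so H\"older's inequality and \eqref{eq:flow} give \eqref{eq:complex}.

Now let $g\ge0$ be any element of $L^2(\gamma)$.
Real trigonometric polynomials are dense in real $L^4(\gamma)$.
Indeed, if $\psi\in L^{4/3}(\gamma)$ annihilates all of them, then the finite signed measure $\psi\,d\gamma$ has zero Fourier transform, so $\psi=0$.
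Choose real trigonometric polynomials $\psi_j\to\sqrt g$ in $L^4(\gamma)$.
The functions $g_j=\psi_j^2+1/j$ are of the form used in Step 2, and $g_j\to g$ in $L^2(\gamma)$.
Since $|t|\le|z|\le1$, both sides of \eqref{eq:complex} are continuous in $g$, and the inequality passes to the limit.
\end{proof}

\begin{cor}
\label{cor:partition}
Let $\cR$ be a partition of $\R^N\times\R^N$ into at most $2^c$ measurable rectangles.
For every $z\in\C$ with $|z|\le1/2$,
\[
\sum_{R_1\times R_2\in\cR}\big|\langle\one_{R_1},T_z\one_{R_2}\rangle\big|\le2^{c|z|^2}.
\]
\end{cor}

\begin{proof}
For $R=R_1\times R_2$, write $\mu_z(R)=\langle\one_{R_1},T_z\one_{R_2}\rangle$.
For real $t$, the number $\mu_t(R)$ is the probability of $R$ under correlation $t$, so $\sum_{R\in\cR}\mu_t(R)=1$.
This settles the case $z=0$.

For $z=t+iy\ne0$, take $a=|z|^{-2}\ge4$.
By Cauchy--Schwarz, $|t|+\sqrt{a-1}\,|y|\le\sqrt a\,|z|=1$.
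Since $\|\one_{R_1}\|_2^2\,\|\one_{R_2}\|_2^2=\mu_0(R)$, Theorem \ref{thm:complex} gives
\[
|\mu_z(R)|\le\mu_t(R)^{1-2/a}\,\mu_0(R)^{1/a}.
\]
Summing over $R$ and applying H\"older's inequality,
\[
\sum_{R\in\cR}|\mu_z(R)|\le\Big(\sum_{R\in\cR}\mu_t(R)\Big)^{1-2/a}\Big(\sum_{R\in\cR}\mu_0(R)\Big)^{1/a}|\cR|^{1/a}\le2^{c/a}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}
\label{pf:lift}

We expand the power of the protocol as a series in the correlation.
The low-order terms will be controlled by the averaging over $\Gamma$, and the high-order terms by Corollary \ref{cor:partition}.

The advantage of a randomized protocol is at most the average, over the random string, of the advantages of the resulting deterministic protocols.
We may therefore fix the random string.
Let $\cR$ be the partition of the input space described in Section \ref{sec:dist}.
Let $\cR'\subseteq\cR$ consist of the rectangles on which $\Pi$ rejects, and let $\phi$ be the indicator of their union.
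For $\pi\in\Gamma$ and $R_2\subseteq\R^N$, put $R_2^\pi=\{x^\pi:x\in R_2\}$.
Define
\[
F(z)=\frac1{|\Gamma|}\sum_{\pi\in\Gamma}\ \sum_{R_1\times R_2\in\cR'}\langle\one_{R_1},T_z\one_{R_2^\pi}\rangle=\sum_{\ell\ge0}a_\ell z^\ell .
\]
By \eqref{eq:series}, the series converges absolutely for $|z|\le1$.
We have $\bB\in R_2$ exactly when $\bB^\pi\in R_2^\pi$.
Hence $F(\rho)$ is the power of $\Pi$ and $F(0)$ is its level, so that
\[
\adv(\Pi)=\Big|\sum_{\ell\ge1}a_\ell\rho^\ell\Big| .
\]

\medskip\noindent\emph{High-order terms.}
For each $\pi$, the sets $R_1\times R_2^\pi$ with $R_1\times R_2\in\cR$ again form a partition into at most $2^c$ rectangles.
Corollary \ref{cor:partition} therefore gives $|F(z)|\le2^{cr^2}$ on the circle $|z|=r$.
By Cauchy's estimate, $|a_\ell|\le2^{cr^2}r^{-\ell}$.
Since $\rho/r\le1/2$,
\begin{equation}
\label{eq:high}
\sum_{\ell>D}|a_\ell|\rho^\ell\le2^{1+cr^2}(\rho/r)^{D+1}.
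\end{equation}

\medskip\noindent\emph{Low-order terms.}
Let $\E_0$ denote expectation under $\PP_0$.
We have $\langle\one_{R_2^\pi},h_k\rangle=\E_0[\one_{R_2}(\bB)h_k(\bB^\pi)]$, so \eqref{eq:series} gives $a_\ell=\E_0[\phi\,\Lambda_\ell]$, where
\[
\Lambda_\ell=\frac1{|\Gamma|}\sum_{\pi\in\Gamma}\sum_{|k|=\ell}h_k(\bA)\,h_k(\bB^\pi)
=\sum_{\mathcal O}\frac1{|\mathcal O|}\sum_{k,k'\in\mathcal O}h_k(\bA)\,h_{k'}(\bB).
\]
Here $\mathcal O$ ranges over the $m_\ell(\Gamma)$ orbits of $\Gamma$ on $\{k:|k|=\ell\}$.
The second equality holds because, for uniform $\pi$, we have $h_k(\bB^\pi)=h_{k'}(\bB)$ with $k'$ uniform on the orbit of $k$.

The products $h_k(\bA)h_{k'}(\bB)$ are orthonormal under $\PP_0$.
So the $\Lambda_\ell$ with $\ell\ge1$ are centered and mutually orthogonal, and $\E_0\Lambda_\ell^2=m_\ell(\Gamma)$.
As $|\phi-\frac12|=\frac12$, Cauchy--Schwarz gives
\begin{equation}
\label{eq:low}
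\Big|\sum_{\ell=1}^Da_\ell\rho^\ell\Big|
=\Big|\E_0\Big[\big(\phi-\tfrac12\big)\sum_{\ell=1}^D\rho^\ell\Lambda_\ell\Big]\Big|
\le\frac12\Big(\sum_{\ell=1}^Dm_\ell(\Gamma)\rho^{2\ell}\Big)^{1/2}.
\end{equation}
Adding \eqref{eq:high} and \eqref{eq:low} proves \eqref{eq:lift}.\qed

\subsection{Proofs of Proposition \ref{prop:count} and Theorem \ref{thm:lower}}
\label{pf:lower}

Throughout this subsection, $L=\log(1/\rho)$.

\begin{proof}[Proof of Proposition \ref{prop:count}]
A multigraph on $n$ vertices is determined up to isomorphism by what remains after its isolated vertices are deleted.
We encode this remainder by a spanning forest together with a multiset of further edges.

Suppose the forest has $b\ge1$ edges.
It has no isolated vertices, so it has at most $2b$ vertices.
There are at most $8^b$ such forests up to isomorphism.
To see this, order the components, root each one, and record its depth-first traversal.
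The forest is then determined by a binary word of length $2b$ and a composition of $b$.

Fix a labeled representative of each forest.
The remaining $j$ edges form a multiset drawn from at most $2b^2$ pairs of vertices, so they can be chosen in at most $\binom{2b^2+j-1}j$ ways.
Since the total number of edges is $\ell=b+j$,
\[
\sum_{\ell=1}^Dm_\ell(S_n)\rho^{2\ell}\le\sum_{b\ge1}(8\rho^2)^b\,I_b,
\qquad\text{where}\quad I_b=\sum_{j=0}^D\binom{2b^2+j-1}j\rho^{2j}.
\]
For any $\theta\in(0,1]$, the negative binomial series and the bound $(1-x)^{-1}\le e^{2x}$ for $0\le x\le1/2$ give
\[
I_b\le\theta^{-D}(1-\theta\rho^2)^{-2b^2}\le\theta^{-D}\exp(4\theta\rho^2b^2).
\]
Put $\lambda=8\rho^2b/L$, so that $4\rho^2b^2=\lambda bL/2$.
If $\lambda\le1$, take $\theta=1$, which gives $I_b\le e^{bL/2}$.
If $\lambda>1$, take $\theta=1/\lambda$.
Then $\exp(4\theta\rho^2b^2)=e^{bL/2}$, while
\[
D\log\lambda\le\frac{D\lambda}e\le\frac{L^2}{6\rho^2}\cdot\frac{8\rho^2b}{eL}=\frac4{3e}\,bL\le\frac{bL}2 .
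\]
In both cases $I_b\le e^{bL}=\rho^{-b}$.
The sum of interest is thus at most $\sum_{b\ge1}(8\rho)^b$, which is at most $16\rho$ because $8\rho\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Apply Theorem \ref{thm:lift} to $S_n$ acting on pairs, with $r=2\rho$ and $D=\lfloor L^2/(6\rho^2)\rfloor$.
By Proposition \ref{prop:count},
\[
\adv(\Pi)\le2\sqrt\rho+2^{4\rho^2c-D}.
\]
We have $c\le L^2/(50\rho^4)$, $\rho^{-2}\ge256$ and $L>2$.
Therefore
\[
4\rho^2c-D\le1-\frac{13}{150}\cdot\frac{L^2}{\rho^2}\le1-22L^2\le-L .
\]
Finally, $2^{-L}\le e^{-L/2}=\sqrt\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
\label{pf:upper}

Let $\xi$ be a standard normal variable.
Simple functions are dense in $L^2$, so we may choose a measurable function $q:\R\to\R\setminus\{0\}$ with finitely many values such that
\[
\E q(\xi)^2=1\qquad\text{and}\qquad\beta:=\E[\xi q(\xi)]>\sqrt{4/(4+\epsilon)} .
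\]
This choice depends only on $\epsilon$.
Put $s=\lfloor(4+\epsilon)\rho^{-2}\log n\rfloor$ and $m=\binom s2$.
The hypothesis on $\rho$ gives $s\le n$, and $s\to\infty$ as $n\to\infty$.

Alice sends $q(A_e)$ for each of the $m$ pairs $e\subseteq[s]$, which takes $O(m)=O(\rho^{-4}\log^2n)$ bits.
For each injection $\sigma:[s]\to[n]$, Bob computes
\[
W(\sigma)=\frac{\sum_{e\subseteq[s]}q(A_e)\,B_{\sigma(e)}}{\big(\sum_{e\subseteq[s]}q(A_e)^2\big)^{1/2}} .
\]
He rejects $H_0$ if $\max_\sigma W(\sigma)\ge\tau$, where $\tau=\sqrt{2(s+1)\log n}$.

Under $\PP_0$, each $W(\sigma)$ is standard normal given $\bA$.
By the union bound, the level is at most $n^se^{-\tau^2/2}=1/n$.

Under $\PP_1$, condition on $\pi$, and let $\sigma$ be the restriction of $\pi$ to $[s]$.
By the law of large numbers,
\[
W(\sigma)=\rho\,\frac{\sum_{e\subseteq[s]}q(A_e)A_e}{\big(\sum_{e\subseteq[s]}q(A_e)^2\big)^{1/2}}+\sqrt{1-\rho^2}\,\xi'
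=(\beta+o_{\PP}(1))\,\rho\sqrt m+\sqrt{1-\rho^2}\,\xi',
\]
where $\xi'$ is standard normal.
Our choice of $s$ gives $\rho^2m/\tau^2\to(4+\epsilon)/4$.
Hence $\beta\rho\sqrt m/\tau$ converges to a limit greater than $1$.
Since $\tau\to\infty$, the power tends to $1$.\qed

\subsection{Proof of Theorem \ref{thm:ER}}
\label{pf:ER}

\emph{Part i.}
We reduce to the Gaussian model by thresholding.
Let $\xi,\xi'$ be jointly normal with standard marginals and correlation $t$, and choose $x_p$ with $\PP(\xi>x_p)=p$.
Let $\psi(t)$ be the correlation between $\one\{\xi>x_p\}$ and $\one\{\xi'>x_p\}$.
By \eqref{eq:series} in dimension one,
\[
\psi(t)=\sum_{j\ge1}w_jt^j,\qquad w_j\ge0,\qquad\sum_{j\ge1}w_j=1,\qquad w_1=\frac{e^{-x_p^2}}{2\pi p(1-p)},
\]
where $\pi$ in the last expression is the numerical constant.
Put $\kappa=w_1>0$.
The function $\psi$ is continuous on $[0,1]$, with $\psi(0)=0$, $\psi(1)=1$ and $\psi(t)\ge\kappa t$.
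So for $\rho\le\kappa/16$ there is a $t>0$ with $\psi(t)=\rho$ and $t\le\rho/\kappa\le1/16$.

The law of a pair of Bernoulli$(p)$ variables is determined by their correlation.
Thresholding all entries at $x_p$ therefore turns the Gaussian model with correlation $t$ into the Erd\H{o}s--R\'enyi model with correlation $\rho$, under both hypotheses and with no communication.
The function $t\mapsto t^{-4}\log^2(1/t)$ is decreasing on $(0,1)$.
Hence a protocol as in part i gives a Gaussian protocol with the same advantage and with cost at most $t^{-4}\log^2(1/t)/50$.
By Theorem \ref{thm:lower}, this advantage is at most $3\sqrt t\le3\sqrt{\rho/\kappa}$.

\medskip\noindent\emph{Part ii.}
Put $\nu=p(1-p)$, $K=9/\nu^2$, $s=\lceil8\nu^{-2}\rho^{-2}\log n\rceil+1$ and $m=\binom s2$.
If $\rho^2\ge K\log n/n$ and $n\ge18$, then $s\le n$.
Alice sends the subgraph induced on $[s]$, which takes $m=O(\rho^{-4}\log^2n)$ bits.
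Bob rejects $H_0$ if some injection $\sigma:[s]\to[n]$ satisfies
\[
\sum_{e\subseteq[s]}(A_e-p)(B_{\sigma(e)}-p)\ge\rho\nu m/2 .
\]
Each summand lies in an interval of length at most $1$.
Under $\PP_0$, for each $\sigma$, the summands are independent with mean $0$.
Under $\PP_1$, given the hidden permutation and with $\sigma$ its restriction to $[s]$, they are independent with mean $\rho\nu$.
In either case, Hoeffding's inequality bounds the probability of a deviation of $\rho\nu m/2$ in a given direction by
\[
\exp(-\rho^2\nu^2m/2)\le n^{-2s}.
\]
The level is therefore at most $n^{-s}$, and the power is at least $1-n^{-2s}$.

The last assertion of the theorem follows from parts i and ii, since $\log(\kappa/\rho)=\Theta(\log n)$ and $\rho\to0$ in the stated range.\qed

\end{document}
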